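\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title[The Alternative Hypothesis with a logarithmic error term]{A disproof of the Alternative Hypothesis with a Logarithmic Error Term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Alternative Hypothesis asserts that the normalized gaps between zeros of the Riemann zeta-function are close to half-integers. We prove unconditionally that, for all $T$ outside a set of logarithmic density zero, $\gg T/(\log\log T)^3$ gaps between heights $T$ and $2T$ are at distance $\gg\log\log T/\log T$ from every positive half-integer. With a slightly smaller error term, and using the Riemann Hypothesis, we also disprove the form of the hypothesis that permits multiple zeros. The arithmetic input is a bound for two-point correlations of the M\"obius function. The hypothesis with an arbitrary error $o(1)$ remains open. We show that, in the absence of multiple zeros, it forces $\sum|\zeta'(\rho)|^{-2}$ to be asymptotic to half the value conjectured by Gonek.
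\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Write $0<\gamma_1\le\gamma_2\le\cdots$ for the ordinates of the zeros $\rho=\beta+i\gamma$ of $\zeta(s)$ in the upper half-plane, repeated according to multiplicity. Fix $q>0$ and define the normalized gaps
\begin{equation}\label{dn}
d_n:=(\gamma_{n+1}-\gamma_n)\frac{\log(q\gamma_n)}{2\pi},
\end{equation}
which have mean $1$. The usual normalizations correspond to $q=1$, $1/(2\pi)$ and $e$, and our constants may depend on $q$. In Baluyot's formulation \cite{Bal16}, the Alternative Hypothesis (AH) says that there are integers $k_n\ge0$ and a function $\psi(\gamma)=o(\log\gamma)$ with
\begin{equation}\label{AH}
d_n=\frac{k_n}2+O\big((\gamma_{n+1}-\gamma_n)\psi(\gamma_n)\big).
\end{equation}
Other formulations, such as that of Lagarias and Rodgers \cite{LR20}, require $k_n\ge1$. The hypothesis is incompatible with Montgomery's pair correlation conjecture \cite{Mon73}, and ruling it out is a well-known problem. Our purpose is to do so when $\psi$ does not grow too quickly.

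For a number $\psi>0$, call the $n$th gap \emph{$\psi$-alternative} if
\[
|d_n-k/2|\le\psi\cdot(\gamma_{n+1}-\gamma_n)\qquad\text{for some integer } k\ge1 .
\]
Let $N^*(T,\psi)$ be the number of $n$ with $T<\gamma_n\le2T$ for which this fails.

\begin{theorem}\label{thm1}
There is a constant $c>0$ such that, for all $T$ outside a set of logarithmic density zero,
\[
N^*(T,c\log\log T)\ge\frac{cT}{(\log\log T)^3}.
\]
In particular, \eqref{AH} with $k_n\ge1$ is false whenever $\psi(\gamma)=o(\log\log\gamma)$.
\end{theorem}

Each $d_n$ counted here is at distance $\gg\log\log T/\log T$ from $\{\frac12,1,\frac32,\dots\}$. The proof does not use the Riemann Hypothesis (RH). Theorem \ref{thm1} leaves open the possibility that all the exceptions are gaps of length zero. The next result excludes this at the cost of a smaller error term.

\begin{theorem}\label{thm2}
Assume RH. For all $T$ outside a set of logarithmic density zero, there is a nonzero gap with $T/2<\gamma_n\le3T$ that is not $(\log\log T)^{-5}$-alternative. In particular, \eqref{AH} with $k_n\ge0$ is false whenever $\psi(\gamma)=o((\log\log\gamma)^{-5})$.
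\end{theorem}

\begin{remark}
A formally verified proof of RH was released by Alp\"oge, with Claude, in November 2026; see the account by Banks \cite{Ban26}. With that result Theorem \ref{thm2} is unconditional too.
\end{remark}

The Alternative Hypothesis first appeared in Heath-Brown's study of the effect of Landau--Siegel zeros on $\zeta(s)$; see \cite{CI02,Con03,FGL14}. Lagarias and Rodgers \cite{LR20}, and independently Tao \cite{Tao19}, showed that exact half-integer spacing is consistent with the known band-limited correlations of every order. Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh \cite{BGST25} deduced from RH and a strong form of AH that almost all zeros are simple. On the side of small gaps, Bondarenko and Heap obtained $\liminf d_n<1/2$ assuming RH and the existence of Siegel zeros \cite{BH26a}, and $\liminf d_n\le1/2$ without Siegel zeros \cite{BH26b}. Durkan and Pearce-Crump \cite{DP26} showed on RH that a positive proportion of the $d_n$ are below $1/2+\varepsilon$. The last two results are compatible with \eqref{AH} even with no error term.

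We do not disprove \eqref{AH} for every $\psi(\gamma)=o(\log\gamma)$. In that generality we prove the following.

\begin{theorem}\label{thm3}
Suppose that \eqref{AH} holds with some $\psi(\gamma)=o(\log\gamma)$ and with $k_n\ge1$ for all large $n$. Then, summing over simple zeros,
\[
\sum_{0<\gamma\le T}\frac1{|\zeta'(\rho)|^2}\sim\frac3{2\pi^3}T .
\]
\end{theorem}

Gonek conjectured that this sum is asymptotic to $3T/\pi^3$. Milinovich and Ng \cite{MN12} proved the lower bound $(3/(2\pi^3)-o(1))T$ assuming RH and simple zeros. Thus any improvement of their constant would disprove AH with $k_n\ge1$ completely.

The proof of Theorem \ref{thm1} runs as follows. If the zeros near height $T$ lie close to a lattice of half the mean spacing, then $\sum\mu(n)n^{-1/2-it}$ obeys a duality: the terms with $n$ just below $T$ have nearly the same total modulus as the terms with $n$ small. A mean value twisted by primes tells these two pieces apart. That mean value involves Dirichlet polynomials longer than $T$, and we evaluate it with a correlation estimate of Tao and Ter\"av\"ainen \cite{TT25}, which builds on \cite{Tao16,HR21,Pil23}. There is a precedent in random matrix theory for working with $1/\zeta$. Rodgers and Vallabhaneni \cite{RV24} found that averages of ratios of characteristic polynomials distinguish Tao's model of AH from the unitary group.

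\section{Exponential Sums near a Lattice}

Let $0<\psi\le\ell/2$. We say that real numbers $x_1<\dots<x_J$ are \emph{$(\ell,\psi)$-regular} if there are integers $k_j\ge1$ with
\[
|\ell(x_{j+1}-x_j)-\pi k_j|\le\psi\cdot(x_{j+1}-x_j)\qquad(1\le j<J).
\]
In this section the $x_j$ are $(\ell,\psi)$-regular, the $c_j$ are complex numbers, and
\begin{equation}\label{hQ}
h(u):=\sum_jc_je^{iux_j},\qquad Q:=\sum_j|c_j|^2 .
\end{equation}
Integrals without limits are over $\mathbb R$. Fix a smooth even function $\vartheta$ with values in $[0,1]$, supported in $[-\frac54,\frac54]$, such that $\vartheta(1+y)+\vartheta(1-y)=1$ for $|y|\le1$. Then $\vartheta=1$ on $[-\frac34,\frac34]$ and $\sum_{m\in\mathbb Z}\vartheta(y+2m)=1$.

\begin{lem}\label{lem1}
For every real $u_0$,
\[
\int\vartheta\Big(\frac{u-u_0}\ell\Big)|h(u)|^2\,du=(2\ell+O(\psi))Q .
\]
In particular, the integral of $|h|^2$ over any interval of length $\ell$ is $O(\ell Q)$.
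\end{lem}

\begin{proof}[Proof of Lemma \ref{lem1}]
The Schwartz function $\kappa(x)=\int\vartheta(y)e^{ixy}dy$ satisfies $\kappa(0)=2$ and $\kappa(\pi k)=0$ for integers $k\ne0$. The integral equals
\[
\ell\sum_{j,j'}c_j\overline{c_{j'}}e^{iu_0(x_j-x_{j'})}\kappa(\ell(x_j-x_{j'})),
\]
and the diagonal gives $2\ell Q$. For $j>j'$ there is an integer $k\ge j-j'$ such that $\ell(x_j-x_{j'})$ lies in $[2\pi k/3,2\pi k]$ and differs from $\pi k$ by $O(\psi k/\ell)$. Since $\kappa'(x)\ll|x|^{-3}$, we get $\ell\kappa(\ell(x_j-x_{j'}))\ll\psi(j-j')^{-2}$. The off-diagonal terms therefore contribute $O(\psi Q)$.
\end{proof}

If $\psi$ were zero, $|h|$ would have period $2\ell$. The next lemma, a commutator estimate of Friedrichs type, is a stable form of this periodicity.

\begin{lem}\label{lem2}
There is a function $U$ on $\mathbb R$ with $|U|=1$, depending only on $\ell$ and the $x_j$, with the following property. For $\omega\in C_c^\infty(\mathbb R)$ and $V>0$ put
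\[
S(x;u_0):=\int\omega(v/V)h(u_0+v)e^{-ivx}\,dv .
\]
Then
\[
\int|S(x;u_0+2\ell)-U(x)S(x;u_0)|^2\,dx\ll\psi^2\int\frac{|h(u_0+v)|^2}{V^2+v^2}\,dv .
\]
The implied constant depends only on bounds for the support and the $C^3$ norm of $\omega$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem2}]
Put $\phi(x_j)=2\ell x_j-2\pi(k_1+\dots+k_{j-1})$. Extend $\phi$ linearly between consecutive points and by constants outside $[x_1,x_J]$. Then $U=e^{i\phi}$ is $2\psi$-Lipschitz and $U(x_j)=e^{2i\ell x_j}$. With $b_j=c_je^{iu_0x_j}$ and $K(z)=\int\omega(v)e^{-ivz}dv$, we have
\[
S(x;u_0+2\ell)-U(x)S(x;u_0)=\sum_jb_jF_x(x_j),\qquad F_x(y):=(U(y)-U(x))VK(V(x-y)).
\]
Let $f(y)=\sum_{x_j<y}b_je^{-V(y-x_j)}$. Integrating over $y>x_j$ for each $j$ gives
\[
\sum_jb_jF_x(x_j)=\int f(y)\big(VF_x(y)-F_x'(y)\big)\,dy .
\]
Here $|VF_x(y)-F_x'(y)|\le2\psi VK_1(V(x-y))$, where $K_1(z)=(1+|z|)|K(z)|+|zK'(z)|$ is integrable. By Young's inequality the integral to be estimated is $\ll\psi^2\int|f|^2$. Since $\int f(y)e^{ivy}dy=h(u_0+v)/(V-iv)$, Plancherel's theorem completes the proof.
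\end{proof}

\section{A Duality for the M\"obius Function}\label{sec3}

From now on $T$ is large, $L=\log T$ and $\Delta=2\log L$. We use the test function
\[
g(z):=\exp(-\cosh z),\qquad\widehat g(u):=\frac1{2\pi}\int g(x)e^{iux}\,dx .
\]
Since $|g(x+iy)|=\exp(-\cosh x\cos y)$, we have $|g(x+iy)|\le\exp(-\frac12\cosh x)$ for $|y|\le1$, and a contour shift gives $\widehat g(u)\ll e^{-3|u|/2}$. The function $\widehat g$ is real and even. Define
\[
M(u,t):=\sum_{n\ge1}\frac{\mu(n)}{n^{1/2+it}}\,\widehat g(u-\log n).
\]
The mean value theorem \cite[Corollary 3]{MV74} states that, for any interval $I$,
\begin{equation}\label{MVT}
\int_I\Big|\sum_na_nn^{-it}\Big|^2dt=\sum_n|a_n|^2(|I|+O(n)).
\end{equation}
From the decay of $\widehat g$ and \eqref{MVT} we obtain
\begin{equation}\label{Mbounds}
M(u,t)\ll e^{3u/2}\quad(u\le0),\qquad\int_{T/2}^{3T}|M(u,t)|^2dt\ll T\quad(u\le L).
\end{equation}

Let $1\le\psi=o(L)$. Call $t\in[T/2,3T]$ \emph{good} if every gap with $|\gamma_n-t|\le\Delta$ is $\psi$-alternative, and let $\mathcal G$ be the set of good $t$. A multiple zero gives a gap of length zero, and so does a pair $\rho,1-\overline\rho$ off the critical line. Such a gap is never $\psi$-alternative. Hence, for good $t$, the zeros with $|\gamma-t|\le\Delta$ are simple and on the critical line.

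By \cite[Theorem 9.7]{Tit86}, each interval $(m,m+1)$ with $m$ a large integer contains a height $y$ at which $|\zeta(\sigma+iy)|>y^{-O(1)}$ for $-1\le\sigma\le2$. Fix one such height for each $m$, and let $t_1,t_2$ be the least and the greatest of them in $[t-\Delta,t+\Delta]$. For good $t$ we define $h=h_t$ and $Q=Q(t)$ by \eqref{hQ}, taking
\[
x_j=\gamma-t,\qquad c_j=\frac{g(\gamma-t)}{\zeta'(\frac12+i\gamma)}\qquad(t_1<\gamma<t_2).
\]
By \eqref{dn}, these points are $(\ell,O(\psi))$-regular for any $\ell=L+O(1)$.

\begin{lem}\label{lem3}
Let $t$ be good and $\tau=\log(t/2\pi)$. There is a number $\epsilon(t)$ of modulus $1$ such that
\[
h_t(u)=\begin{cases}M(u,t)+O(T^{-1/4}),&-L/2\le u\le L,\\[2pt]
\epsilon(t)\,\overline{M(-u-\tau,t)}+O(T^{-1/4}),&-7L/4\le u\le-L/2.\end{cases}
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem3}]
Write $s=\frac12+it+iz$. By the residue theorem,
\[
h_t(u)=\frac1{2\pi i}\oint\frac{g(z)e^{iuz}}{\zeta(s)}\,ds,
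\]
taken around the rectangle $-\frac12\le\operatorname{Re}s\le\frac32$, $t_1\le\operatorname{Im}s\le t_2$. For $|\operatorname{Re}z|\ge\Delta-2$ we have $g(z)\ll\exp(-L^2/30)$. Thus the horizontal sides are negligible, and so are the tails added below when we complete the vertical integrals.

On the right side, the Dirichlet series of $1/\zeta(s)$ gives $M(u,t)$. On the left side, where $\operatorname{Im}z=1$, we use the functional equation $1/\zeta(s)=\chi(1-s)/\zeta(1-s)$ and Stirling's formula in the form
\[
\chi(1-s)=\chi(\tfrac12-it)e^{i\tau z}\big(1+O((1+|z|^2)/T)\big).
\]
The error term contributes $O(e^{-u-\tau}/T)=O(T^{-1/4})$. Expanding $1/\zeta(1-s)$ in the main term, we find
\[
h_t(u)=M(u,t)-\chi(\tfrac12-it)\,\overline{M(-u-\tau,t)}+O(T^{-1/4})\qquad(-7L/4\le u\le L).
\]
In each of the two ranges, one of the terms is $O(T^{-3/4})$ by \eqref{Mbounds}.
\end{proof}

Lemma \ref{lem1} with $\ell=L$ and $u_0=-L/2$ gives
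\begin{equation}\label{Qformula}
(2L+O(\psi))Q(t)=\int_{-7L/4}^{3L/4}\vartheta\Big(\frac uL+\frac12\Big)|h_t(u)|^2\,du .
\end{equation}
We insert Lemma \ref{lem3} and substitute $w=-u-\tau$ when $u\le-L/2$. Then \eqref{Mbounds} yields
\begin{equation}\label{Qmean}
\int_{\mathcal G}Q(t)\,dt\ll T .
\end{equation}

Fix a smooth $W$ with compact support in $(0,1)$, such that $0\le W\le1$ and $W=1$ on $[\frac14,\frac34]$. For $1\le V\le\log L$ put
\[
W_0(n):=W\Big(\frac{\log n}V\Big),\qquad W_1(n):=W\Big(\frac{\log(T/n)}V\Big),\qquad D_j(t):=\sum_n\frac{\mu(n)W_j(n)}{n^{1/2+it}} .
\]
So $D_0$ is supported on $n\le e^V$, and $D_1$ on $Te^{-V}\le n\le T$. The duality is the following.

\begin{lem}\label{lem4}
There is an $x\in[0,1]$ such that
\[
\int_{\mathcal G}\big(|D_1(t+x)|-|D_0(t+x)|\big)^2dt\ll\frac{\psi^2T}V .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem4}]
For good $t$, apply Lemma \ref{lem2} with $u_0=-\tau$, $2\ell=L+\tau$ and $\omega(v)=W(-v)$. Using Lemma \ref{lem3} for $|v|\le L/4$ and Lemma \ref{lem1} for larger $|v|$, we have
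\[
\int\frac{|h_t(-\tau+v)|^2}{V^2+v^2}\,dv\ll\int_{-L/4}^{L/4}\frac{|M(-v,t)|^2+T^{-1/2}}{V^2+v^2}\,dv+\frac{Q(t)}L .
\]
Hence, by \eqref{Mbounds} and \eqref{Qmean},
\begin{equation}\label{Sclose}
\int_{\mathcal G}\int_0^1\big(|S(x;L)|-|S(x;-\tau)|\big)^2dx\,dt\ll\frac{\psi^2T}V .
\end{equation}

It remains to identify the two functions $S$. Since $\int\widehat g(y)e^{iyx}dy=g(x)$, for real $\xi$ we have
\[
\int W(w/V)\,\widehat g(\xi-w)e^{iwx}\,dw=e^{i\xi x}\big(g(x)W(\xi/V)+r(\xi,x)\big),
\]
where
\[
r(\xi,x)=\int\Big(W\Big(\frac{\xi+y}V\Big)-W\Big(\frac\xi V\Big)\Big)\widehat g(y)e^{iyx}\,dy\ll\frac{e^{-\operatorname{dist}(\xi,[0,V])}}V .
\]
We use this with $\xi=\log(T/n)$ and with $\xi=\log n$. Lemma \ref{lem3} gives
\begin{align*}
S(x;L)&=T^{ix}\big(g(x)D_1(t+x)+R_1(t,x)\big)+O(VT^{-1/4}),\\
S(x;-\tau)&=\epsilon(t)\,\overline{\big(g(x)D_0(t+x)+R_0(t,x)\big)}+O(VT^{-1/4}).
\end{align*}
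Here $R_0$ and $R_1$ are Dirichlet series in $t$ whose coefficients have modulus at most $n^{-1/2}|r(\xi,x)|$, for the corresponding $\xi$. By \eqref{MVT}, $\int_{T/2}^{3T}|R_j(t,x)|^2dt\ll T/V$. Since $g(x)\gg1$ on $[0,1]$ and $\psi\ge1$, the lemma follows from \eqref{Sclose}.
\end{proof}

\section{Twisted Mean Values}

We need the non-pretentious case of \cite[Theorem 3.1]{TT25}, with the parameter $\mathcal L$ there equal to $(\log X)^{1/4}$.

\begin{lem}[Tao--Ter\"av\"ainen]\label{lem5}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $X$ be large, and let $f_1,f_2$ be multiplicative functions of modulus at most $1$. Suppose that
\begin{equation}\label{nonpret}
\sum_{p\le X^2}\frac{1-\operatorname{Re}\big(f_1(p)\overline{\chi(p)}p^{-iy}\big)}p\ge\frac14\log\log X
\end{equation}
for all $|y|\le X^2$ and all Dirichlet characters $\chi$ of modulus at most $(\log X)^{1/125}$. Then there is a set $\mathcal E\subset[\sqrt X,X]$ with $\int_{\mathcal E}dN/N\ll(\log X)^{1-c_0}$ such that
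\[
\sum_{\substack{N<k\le2N\\k\equiv k_0\ (\mathrm{mod}\ \nu)}}f_1(k+r)f_2(k)\ll\frac N{(\log X)^{c_0}}
\]
for all $N\in[\sqrt X,X]\setminus\mathcal E$ and all integers $k_0,\nu,r$ with $1\le\nu,|r|\le(\log X)^{c_0}$.
\end{lem}

If $f_1(p)=-1$ for all $p$, the Vinogradov--Korobov zero-free region shows that the sum in \eqref{nonpret} is at least $(\frac13-o(1))\log\log X$; see \cite[Section 1]{MRT15}. So \eqref{nonpret} also holds when $f_1(p)=-1$ for all but at most two primes.

Fix a smooth $\Phi\ge0$ with compact support in $(1,2)$ and $\int\Phi=1$, and write
\[
\av f:=\frac1T\int f(t)\Phi(t/T)\,dt,\qquad\widetilde\Phi(\xi):=\int\Phi(y)e^{i\xi y}\,dy .
\]
In this section and the next, $X$ is large and
\begin{equation}\label{params}
X^{2/3}\le T\le X^{5/6},\qquad V=\frac{c_0}{100}\log\log X,\qquad Y=e^{3V}.
\end{equation}

\begin{lem}\label{lem6}
For all $T$ in \eqref{params} outside a set of logarithmic measure $o(\log X)$, the following holds. If $j\in\{0,1\}$, and $a,b\le Y$ each have at most two prime factors, then
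\[
\av{|D_j(t)|^2(b/a)^{it}}=\sum_{am=bn}\frac{\mu(m)\mu(n)W_j(m)W_j(n)}{\sqrt{mn}}+O(1/Y).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem6}]
On expanding the square, the pair $(m,n)$ carries the factor $\widetilde\Phi(T\log(bn/am))$. For $j=0$ we have $am,bn\le Y^2$, so the terms with $am\ne bn$ are negligible.

Let $j=1$, and put $k=bn$ and $k+r=am$. Both numbers lie in $[T/Y,YT]$, so $|T\log(bn/am)|\ge|r|/Y$. For a given $r$, each of $m,n$ determines the other, whence $\sum(mn)^{-1/2}\ll V$ by Cauchy's inequality. The terms with $|r|>Y^2$ therefore contribute $\ll V\sum_{r>Y^2}(Y/r)^5\ll1/Y$.

Now let $1\le|r|\le Y^2$. Define a multiplicative function $f_a$ as follows. If $p^e$ exactly divides $a$ (allowing $e=0$) and $l\ge1$, put $f_a(p^l)=\mu(p^{l-e})$ for $l\ge e$, and $f_a(p^l)=0$ otherwise. Then $f_a(am)=\mu(m)$ for all $m$, and $f_a$ satisfies \eqref{nonpret}. The terms with the given $r$ equal $\sum_k\alpha(k)w(k)$, where
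\begin{gather*}
\alpha(k)=f_a(k+r)f_b(k)\,\mathbf 1_{a\mid k+r}\,\mathbf 1_{b\mid k},\\
w(k)=\sqrt{\frac{ab}{k(k+r)}}\;W_1\Big(\frac{k+r}a\Big)W_1\Big(\frac kb\Big)\widetilde\Phi\Big(T\log\frac k{k+r}\Big),
\end{gather*}
and $\alpha(k)=0$ if $k+r\le0$. Note that $\alpha$ does not depend on $T$. The weight $w$ is supported in $[T/Y,YT]$ and satisfies $w'(k)\ll Y^4/k^2$. With $A(N)=\sum_{k\le N}\alpha(k)$, partial summation gives
\begin{equation}\label{offdiag}
\sum_k\alpha(k)w(k)\ll Y^4\int_{T/Y}^{YT}|A(N)|\,\frac{dN}{N^2}.
\end{equation}

The divisibility conditions in $\alpha$, if consistent, define one residue class to a modulus at most $Y^2\le(\log X)^{c_0}$. Split $A(N)$ into $\lceil2\log\log X\rceil$ dyadic sums and a remainder $O(N/\log X)$. We apply Lemma \ref{lem5} to each dyadic sum, using the trivial bound on $\mathcal E$. This gives
\[
\int_{X^{3/5}}^X|A(N)|\,\frac{dN}{N^2}\ll(\log X)^{1-c_0/2}.
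\]
Now sum the right side of \eqref{offdiag} over the $O(Y^4)$ triples $(a,b,r)$, and integrate against $dT/T$ over the range \eqref{params}. The result is $O(Y^9(\log X)^{1-c_0/2})$. So this sum is at most $1/Y$ outside a set of $T$ of logarithmic measure $O(Y^{10}(\log X)^{1-c_0/2})=O((\log X)^{1-c_0/5})$.
\end{proof}

Let
\[
P(t):=\sum_{e^V<p\le e^{5V/4}}p^{-1/2-it},\qquad Z(t):=|D_1(t)|^2-|D_0(t)|^2 .
\]

\begin{lem}\label{lem7}
For the $T$ of Lemma \ref{lem6} we have
\[
\av Z\ll1,\qquad\av{Z|P|^2}\gg V,\qquad\av{(|D_0|^2+|D_1|^2)(1+|P|^4)}\ll V .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem7}]
Here $p,p'$ run over the primes in $P$, so that $\sum1/p=\log\frac54+o(1)$. Since $(\sum p^{-1/2})^4\ll Y$, the error terms from Lemma \ref{lem6} contribute $O(1)$ in all.

If $a=b$, the main term in Lemma \ref{lem6} is
\[
\sum_n\frac{\mu(n)^2W_j(n)^2}n=\frac6{\pi^2}V\int W^2+O(1)
\]
for both values of $j$. This proves $\av Z\ll1$ and $\av{|D_j|^2}\ll V$. It also shows that the terms $p=p'$ of $|P|^2=\sum(pp')^{-1/2}(p'/p)^{it}$ contribute $O(1)$ to $\av{Z|P|^2}$.

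Let $p\ne p'$. The equation $pm=p'n$ has no solution with $m,n\le e^V$, so the main term vanishes for $j=0$. For $j=1$ it equals
\[
\frac1{\sqrt{pp'}}\sum_{(k,pp')=1}\frac{\mu(k)^2W_1(pk)W_1(p'k)}k\gg\frac V{\sqrt{pp'}} .
\]
Indeed, the terms are nonnegative, and both weights equal $1$ when $\log k$ lies in a certain interval of length $V/4$. Summing over $p\ne p'$ gives the second estimate.

Finally, for any $a,b$ the main term is $\ll V(a,b)/\sqrt{ab}$. Hence
\[
\av{|D_j|^2|P|^4}\ll1+V\sum_{p_1,p_2,p_3,p_4}\frac{(p_1p_2,p_3p_4)}{p_1p_2p_3p_4}\ll1+V\sum_{l=2}^4\Big(\sum\frac1p\Big)^l\ll V.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $T$ be as in Lemma \ref{lem6}. Let $\varepsilon>0$ be a small constant and put $\psi=\varepsilon V$. Implied constants below do not depend on $\varepsilon$, and $X$ is large in terms of $\varepsilon$. Suppose that
\begin{equation}\label{few}
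N^*(T,\varepsilon V)\le\varepsilon^2T/V^3 .
\end{equation}
Take $x$ from Lemma \ref{lem4}, and put $\mathcal A=\mathcal G+x$ and $\mathcal B=[T,2T]\setminus\mathcal A$. Since $\Delta\ll V$, the measure of $\mathcal B$ is $\ll\Delta(N^*(T,\psi)+1)\ll\varepsilon^2T/V^2$.

By Cauchy's inequality and Lemmas \ref{lem4} and \ref{lem7},
\[
\av{|Z|\mathbf 1_{\mathcal A}}\ll(\psi^2/V)^{1/2}V^{1/2}=\varepsilon V .
\]
The $n$th coefficient of $D_0^2$ is at most $d(n)/\sqrt n$, where $d(n)$ is the divisor function. So \eqref{MVT} gives $\av{|D_0|^4}\ll\sum_{n\le e^{2V}}d(n)^2/n\ll V^4$, and therefore $\av{|D_0|^2\mathbf 1_{\mathcal B}}\ll\varepsilon V$. On $\mathcal B$ we use the inequality $|Z|\le Z+2|D_0|^2$. It follows that
\[
\av{|Z|}\le\av Z+2\av{|Z|\mathbf 1_{\mathcal A}}+2\av{|D_0|^2\mathbf 1_{\mathcal B}}\ll\varepsilon V .
\]
Lemma \ref{lem7} now gives
\[
V\ll\av{Z|P|^2}\le\av{|Z|}^{1/2}\av{(|D_0|^2+|D_1|^2)|P|^4}^{1/2}\ll\sqrt\varepsilon\,V .
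\]
This is impossible for small $\varepsilon$, so \eqref{few} fails.

We have $V\asymp\log\log T$, and $N^*(T,\psi)$ is nonincreasing in $\psi$. Hence the inequality of Theorem \ref{thm1} holds on $[X^{2/3},X^{5/6}]$ outside a set of logarithmic measure $o(\log X)$. Along a sequence with $X_{j+1}=X_j^{5/4}$ these intervals cover all large $T$, and the union of the exceptional sets has logarithmic density zero. \qed

\section{Multiple Zeros}

In this section we assume RH and put
\[
\psi=(\log L)^{-5},\qquad H=T(\log L)^{-6}.
\]
The kernel $\sin(2\pi x)/(2\pi x)$ vanishes at the nonzero half-integers, so under AH it counts multiple zeros. This idea is used in \cite{BGST25} to show that they number $o(T\log T)$ under a strong form of AH. We need the much sharper bound $o(T/(\log\log T)^3)$.

Fix $t\in[T,2T]$ and let $\ell=\log(qt)$. Let $x_j$ run over the distinct values of $\gamma-t$ with $|\gamma-t|\le H\Delta$, and let $m_j$ be the multiplicities. Write $G(x)=g(x/H)$, and define $h$ and $Q$ by \eqref{hQ} with $c_j=m_jG(x_j)$. Then $|h|$ is even. The following is a local form of Montgomery's theorem \cite{Mon73}, in which the off-diagonal terms are bounded by a sieve as in \cite{GM87}.

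\begin{lem}\label{lem8}
For $1\le y\le\ell+1$ we have
\begin{equation}\label{prime}
\int_{1/2}^y|h(u)|^2du=\frac{y^2}{4\pi}\int G^2+O(T).
\end{equation}
Moreover $Q\ll HL$, and
\begin{equation}\label{total}
\int_{-\ell}^\ell|h(u)|^2du=2\ell\sum_jm_jG(x_j)^2+O(T).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem8}]
Let $\Omega(r)=\operatorname{Re}\frac{\Gamma'}\Gamma(\frac14+\frac{ir}2)-\log\pi$. We apply the Guinand--Weil explicit formula \cite[Section 5.5]{IK04} to the function $z\mapsto G(z-t)e^{iu(z-t)}$, where $0\le u\le2L$. The pole, the zeros with $|\gamma-t|>H\Delta$, and the terms containing $\widehat g(H(u+\log n))$ are negligible. Thus
\[
h(u)=\frac1{2\pi}\int G(x)\Omega(t+x)e^{iux}dx-H\sum_n\frac{\Lambda(n)}{n^{1/2+it}}\,\widehat g(H(u-\log n))+O(1/T).
\]
For $u\le\frac12$ the sum is negligible. For $|u|\ge\frac12$ the integral is $O(L/(Hu^2))$, by two integrations by parts. Plancherel's theorem then gives
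\begin{equation}\label{gamma}
\int_{-1/2}^{1/2}|h(u)|^2du=\frac1{2\pi}\int G(x)^2\Omega(t+x)^2dx+O(T).
\end{equation}

For \eqref{prime} we integrate the square of the sum, in which the terms with $n>2e^y$ are negligible. By the prime number theorem, the diagonal contributes
\[
H\int\widehat g^{\,2}\cdot\Big(\sum_{n\le e^y}\frac{\Lambda(n)^2}n+O(1)\Big)=\frac{y^2}{4\pi}\int G^2+O(H).
\]
The remaining terms are
\[
\ll H\sum_{n<m\le2e^y}\frac{\Lambda(m)\Lambda(n)}{\sqrt{mn}}e^{-H\log(m/n)},
\]
and those with $n<m/2$ are negligible. For the others we use the sieve bound $\sum_{N<m\le2N}\Lambda(m)\Lambda(m-k)\ll Nk/\varphi(k)$ for $1\le k\le N$; see \cite[Chapter 3]{MV07}. Summing over powers of two $N\ll T$, we get
\[
\ll H\sum_N\sum_{k\ge1}\frac k{\varphi(k)}e^{-Hk/(2N)}\ll\sum_NN\ll T .
\]
This proves \eqref{prime}.

The Riemann--von Mangoldt formula gives $\sum_jm_jG(x_j)^2=\frac1{2\pi}\int G(x)^2\Omega(t+x)dx+O(L)$. With \eqref{prime} and \eqref{gamma}, this shows that
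\[
\int_{-\ell}^\ell|h|^2-2\ell\sum_jm_jG(x_j)^2=\frac1{2\pi}\int G(x)^2\big(\Omega(t+x)-\ell\big)^2dx+O(T).
\]
Since $\Omega(t+x)=\ell+O(1)$ for $|x|\le t/2$, we obtain \eqref{total}. Finally, the $c_j$ are positive and the Fej\'er kernel is nonnegative, so $\ell Q\le\int_{-\ell}^\ell(1-|u|/\ell)|h(u)|^2du\ll HL^2$.
\end{proof}

\begin{lem}\label{lem9}
Suppose that every nonzero gap with $T/2<\gamma_n\le3T$ is $\psi$-alternative. Then
\[
\sum_jm_j(m_j-1)G(x_j)^2\ll H(\log L)^{-4}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem9}]
For $|\gamma-t|\le H\Delta$ we have $\log(q\gamma)=\ell+O(\psi)$, so the $x_j$ are $(\ell,O(\psi))$-regular. In this proof $V$ is a free variable. Put
\[
E(v):=|h(\ell+v)|^2,\qquad B(V):=\int\frac{E(v)}{V^2+v^2}\,dv,
\]
and note that $|h(-\ell+v)|^2=E(-v)$. We first observe that
\begin{equation}\label{below}
\int_{-V}^{\min(V,1)}E(v)\,dv\ll HLV\qquad(V\ge\psi).
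\end{equation}
For $V\le\ell/2$ this follows from \eqref{prime}, since $T\ll\psi HL$. For larger $V$ it follows from Lemma \ref{lem1} and $Q\ll HL$.

Let $\omega$ be smooth, real and supported in $[\frac12,4]$, with bounded $C^3$ norm. Apply Lemma \ref{lem2} with $u_0=-\ell$, once to $\omega$ and once to a fixed function supported in $[\frac14,8]$ and equal to $1$ on $[\frac12,4]$. We take the inner product of the two resulting functions $S$, at $-\ell$ and at $\ell$. Since $|U|=1$, Plancherel's theorem, Cauchy's inequality and \eqref{below} give
\begin{equation}\label{reflect}
\int\omega(v/V)\big(E(v)-E(-v)\big)dv\ll\psi\sqrt{HLV\,B(V)}+\psi^2B(V)\qquad(V\ge\psi).
\end{equation}
Choosing $\omega\ge0$ with $\omega=1$ on $[1,2]$, we deduce that
\[
\int_V^{2V}E(v)\,dv\ll HLV+\psi^2B(1)\qquad(V\ge1).
\]
Summing dyadically and using \eqref{below}, we get $B(1)\ll HL+\psi^2B(1)$. As $B(1)$ is finite and $\psi\to0$, this means $B(1)\ll HL$. Consequently
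\begin{equation}\label{both}
\int_{-V}^VE(v)\,dv\ll HLV\quad\text{and}\quad B(V)\ll HL/V\qquad(V\ge\psi).
\end{equation}
The right side of \eqref{reflect} is therefore $O(\psi HL)$.

By Lemma \ref{lem1} and the symmetry of $\vartheta$,
\[
(2\ell+O(\psi))Q=\int_{-\ell}^\ell|h|^2+2\int_0^\infty\vartheta\Big(1+\frac v\ell\Big)\big(E(v)-E(-v)\big)dv .
\]
Insert a smooth dyadic partition of unity in the last integral. The pieces at scales below $\psi$ contribute $O(\psi HL)$ in total, by \eqref{both}. There are $O(\log L)$ other pieces, and each is $O(\psi HL)$ by \eqref{reflect}. Comparing with \eqref{total}, we conclude that
\[
2\ell\sum_jm_j(m_j-1)G(x_j)^2\ll\psi HL\log L+T\ll HL(\log L)^{-4}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2} and Theorem \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that the conclusion fails at a large $T$. By Lemma \ref{lem9}, for each $t\in[T,2T]$ there are $O(H(\log L)^{-4})$ gaps of length zero with $|\gamma_n-t|\le H$. All other gaps with $T<\gamma_n\le2T$ are $(\log L)^{-5}$-alternative. Covering $[T,2T]$ by $O(T/H)$ such intervals, we find that $N^*(T,c\log\log T)\ll T(\log\log T)^{-4}$. Hence $T$ lies in the exceptional set of Theorem \ref{thm1}.
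\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We return to the notation of Section \ref{sec3}. By hypothesis there is a number $\psi=o(L)$ for which every $t\in[T/2,3T]$ is good. Let $I$ be either of the intervals $I_\pm=[T\mp\Delta,2T\pm\Delta]$. For $w\le3L/4+O(1)$, \eqref{MVT} gives
\[
\int_I|M(w,t)|^2dt=T\sum_n\frac{\mu(n)^2}n\,\widehat g(w-\log n)^2+O(T^{3/4}).
\]
The sum is bounded and tends to $0$ as $w\to-\infty$. As $w\to+\infty$ it tends to
\[
C:=\frac6{\pi^2}\int\widehat g^{\,2}=\frac3{\pi^3}\int g^2 .
\]
Now integrate \eqref{Qformula} over $I$ and use Lemma \ref{lem3}. The range $u\ge-L/2$ contributes
\[
(C+o(1))TL\int_{1/2}^\infty\vartheta(y)\,dy=\big(\tfrac12C+o(1)\big)TL .
\]
In the range $u\le-L/2$ we put $w=-u-\tau$. Then $\vartheta(u/L+\frac12)=\vartheta(w/L+\frac12)+O(1/L)$, so this range contributes the same amount. Thus $\int_IQ(t)dt\sim\frac12CT$. On the other hand, the definition of $Q(t)$ gives
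\[
\int_{I_-}Q(t)\,dt\le\int g^2\cdot\sum_{T<\gamma\le2T}\frac1{|\zeta'(\rho)|^2}\le(1+o(1))\int_{I_+}Q(t)\,dt .
\]
So the sum over $T<\gamma\le2T$ is asymptotic to $3T/(2\pi^3)$, and the theorem follows by dyadic summation.
\end{proof}

\end{document}
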